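# Rough stochastic equations and robust filtering at the sharp regularity threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $dX=b(X)\,dt+\sigma(X)\,dB+c(X)\,d\boldsymbol\eta$, where $B$ is a Brownian motion and $\boldsymbol\eta$ is a deterministic geometric $1/p$-Hölder rough path, $p>2$. Existing well-posedness results require $c\in C^\gamma$ with $\gamma\ge p$. For nondegenerate $\sigma$ we show that the law of $X$, and the associated rough PDE, are well defined and stable as soon as $\gamma>p-\frac32$. This exponent is sharp. Strong solutions are obtained for $\gamma>p-1$. As a consequence, the nonlinear filter with correlated noise is a continuous function of the observation rough path, in total variation, for all $C^\gamma$ coefficients with $\gamma>\frac12$. This fails at $\gamma=\frac12$.

## 1. Introduction

Diehl, Oberhauser and Riedel [DOR] studied the rough SDE

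$$dX=b(X)\,dt+\sigma(X)\,dB+c(X)\,d\boldsymbol\eta \tag{1.1}$$

in order to weaken the regularity assumptions in two problems. One is the rough PDE

$$-du=\mathcal Lu\,dt+\sum_{i=1}^m(c_i\cdot\nabla+h_i)u\,d\boldsymbol\eta^i,\qquad \mathcal L=\tfrac12a:\nabla^2+b\cdot\nabla+k, \tag{1.2}$$

on $[0,T]\times\mathbb R^d$. The other is Clark's problem [Cl] of finding a version of the nonlinear filter that is continuous in the observation. We determine how much regularity these problems need when $a=\sigma\sigma^\top$ is uniformly elliptic.

### 1.1 Known results

Without Brownian noise, (1.1) is well posed for $c\in C^\gamma$, $\gamma>p$ (Lyons [Ly]). Davie [Da] showed that uniqueness can fail for $\gamma<p$, and existence for $\gamma<p-1$.

With Brownian noise and $2<p<3$, [DOR] requires $\sigma,c\in C^\gamma$ with $\gamma>p$; see [DFS] for (1.2). Friz, Hocquet and Lê [FHL] allow Lipschitz $\sigma$ and $c\in C^p$. They raise the question of "well-posedness for non-degenerate low regularity coefficients à la Stroock–Varadhan, with accompanying analytic questions for rough PDEs". Bugini, Coghi, Lê and Ling [BCLL] solve the martingale problem in the Young case. Huber [Hu] proves weak existence and a Yamada–Watanabe theorem in the rough case. Regularisation results for fractional Brownian drivers include [GH, MM].

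Robustness of the filter with correlated noise was proved by Crisan, Diehl, Friz and Oberhauser [CDFO] for $c,h\in C^{4+\varepsilon}$. In [DOR] this became $C^{2+\varepsilon}$. The recent theory of Bugini, Friz, Lê and Zhang [BFLZ] still requires $c\in C^{2+\varepsilon}$.

To my knowledge, the following exponents for $c$ were the best available, with or without ellipticity.

| | Previously | This paper |
|---|---|---|
| Law of (1.1), and the PDE (1.2) | $\gamma\ge p$ | $\gamma>p-\frac32$, sharp |
| Strong solutions of (1.1) | $\gamma\ge p$ | $\gamma>p-1$ |
| Robust filter | $\gamma>2$ | $\gamma>\frac12$, false at $\frac12$ |

### 1.2 Results

For $\beta\in\{0,1,2,\dots\}$, let $\|\cdot\|_\beta$ be the $C_b^\beta$ norm. For other real $\beta$, it is the Hölder–Besov norm of $C^\beta=B^\beta_{\infty,\infty}$. Write $\eta^{(j)}_{s,t}$ for the $j$-fold iterated integrals of a path in $\mathbb R^m$, and set

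$$\rho_p(\boldsymbol\eta,\bar{\boldsymbol\eta})=\max_{1\le j\le p}\ \sup_{s<t}\frac{|\eta^{(j)}_{s,t}-\bar\eta^{(j)}_{s,t}|}{(t-s)^{j/p}},\qquad |\boldsymbol\eta|_p=\rho_p(\boldsymbol\eta,0).$$

The space $\mathscr C_p$ of geometric rough paths is the completion of the smooth paths under $\rho_p$. Any $p>2$ is allowed.

Write $A=(a,b,k,c,h)$. Let $\mathcal D(\kappa,R)$ be the set of data $(A,\boldsymbol\eta)$ with $a=a^\top\ge R^{-1}I$, $\boldsymbol\eta\in\mathscr C_p$ and

$$\|a\|_\kappa+\|(b,k)\|_{\kappa-1}+\|(c,h)\|_{\kappa+p-2}+|\boldsymbol\eta|_p\le R.$$

We use the metric $\operatorname{dist}=\|A-\bar A\|_{-1}+\rho_p(\boldsymbol\eta,\bar{\boldsymbol\eta})$. Data are *smooth* if $A\in C_b^\infty$ and $\eta$ is smooth. By mollification, every element of $\mathcal D(\kappa,R)$ is a limit of smooth data in $\mathcal D(\kappa,2R)$. For smooth data, the propagator of (1.2) is

$$P_{s,t}f(x)=\mathbb E\Big[f(X_t)\exp\Big(\int_s^tk(X_r)\,dr+\int_s^th(X_r)\,d\eta_r\Big)\ \Big|\ X_s=x\Big].$$

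**Theorem 1 (rough PDE).** *Let $\kappa>\frac12$. The map $(A,\eta)\mapsto P$ has a unique extension that is continuous on every $\mathcal D(\kappa,R)$. The kernels $P_{s,t}(x,\cdot)$ are nonnegative and absolutely continuous, and $P_{s,r}P_{r,t}=P_{s,t}$. For $\theta<\frac12$ sufficiently close to $\frac12$ there are $C,\alpha>0$ such that, uniformly on $\mathcal D(\kappa,R)$ and for $0\le s<t\le T$,*

$$C^{-1}\le P_{s,t}1\le C,\qquad \|P_{s,t}f\|_{1+\theta}\le C(t-s)^{-(1+\theta)/2}\sup|f|, \tag{1.3}$$

$$\|(P_{s,t}-\bar P_{s,t})f\|_0\le C\operatorname{dist}^\alpha\|f\|_2, \tag{1.4}$$

$$\sup_x\|P_{s,t}(x,\cdot)-\bar P_{s,t}(x,\cdot)\|_{TV}\le C(t-s)^{-\theta/2}\operatorname{dist}^\alpha. \tag{1.5}$$

**Theorem 2 (rough SDE).** *Let $k=h=0$. Let smooth data $(A^j,\eta^j)$ converge to $(A,\boldsymbol\eta)$ in $\mathcal D(\kappa,R)$, where $a^j=\sigma^j(\sigma^j)^\top$ and $\sigma^j\in C_b^\infty$. Let $X^j$ solve (1.1) with these data and $X^j_0=x$.*

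*(a) If $\kappa>\frac12$, then $X^j$ converges in law on $C([0,T];\mathbb R^d)$ to the Markov process with transition kernels $P_{s,t}$.*

*(b) If $\kappa>1$, and the $\sigma^j$ are uniformly Lipschitz and converge uniformly to $\sigma$, then $X^j$ converges uniformly in probability. The limit is adapted to $B$ and depends only on $(x,b,\sigma,c,\boldsymbol\eta)$.*

Next consider the Itô filtering model

$$dX=b(X)\,dt+\sigma(X)\,dB+c(X)\,dW,\qquad dY=h(X)\,dt+dW, \tag{1.6}$$

where $X_0\sim\mu$, $Y_0=0$, and $B,W$ are independent Brownian motions. Let $\mathbf Y$ be the Stratonovich lift of $Y$.

**Theorem 3 (robust filter).** *Let $b,\sigma,c,h\in C^\gamma$ with $\gamma>\frac12$, and let $\sigma\sigma^\top$ be uniformly elliptic. Let $2<p<\gamma+\frac32$ and $0<t\le T$. There is a map $\Pi_t$ from $\mathscr C_p$ to the probability measures on $\mathbb R^d$, Hölder continuous in total variation on bounded sets, such that*

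$$\operatorname{Law}(X_t\mid Y_r,\ r\le t)=\Pi_t(\mathbf Y)\quad\text{a.s.}$$

**Theorem 4 (sharpness).** *Let $d=2$, $T=1$, $\sigma=I$, $b=k=h=0$ and $X_0=0$.*

*(a) Let $p>2$ and $0<\gamma<p-\frac32$. There are $c\in C^\gamma$ and smooth paths $\eta^j\to0$ in $\mathscr C_p$ such that the solutions $X_1^j$ of (1.1) do not converge in law to $B_1$.*

*(b) There is $c\in C^{1/2}$ such that, in (1.6), $\mathbb E[\tanh(e_2\cdot X_1)\mid Y]$ has no version that is continuous on $\mathscr C_p$, for any $p>2$.*

As in [DOR], solutions are defined as limits of classical solutions. Unlike the earlier filtering results, ours need ellipticity and coefficients independent of $Y$. We make no claim about the endpoint $\gamma=p-\frac32$, or about optimality in Theorem 2(b).

### 1.3 Method

The threshold has a simple heuristic. Loops of size $\ell$ and duration $\ell^p$ turn a mode of $c$ with wavelength $\ell$ and amplitude $\ell^\gamma$ into a drift of amplitude $\ell^{\gamma+1-p}$. Brownian noise tolerates drifts of regularity above $-\frac12$ (see [FIR]).

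For the proof we truncate the coefficients at wavelength $\ell$. On time intervals of length $\ell^2$, the flow transformation used in [CDFO] is then uniformly controlled. Consecutive truncations differ by about $\ell^{1+\kappa}$ on each interval, which is too much to sum over $\ell^{-2}$ intervals. The main step, Lemma 7(b), uses translation covariance to improve this to $\ell^{2+\varepsilon}$ in a negative norm. An induction on scales then gives uniform bounds.

## 2. Standard tools

**(T1) Function spaces** [BCD, Ch. 2]. We use the usual interpolation inequalities. Put $\tau_zf=f(\cdot+z)$. For $0<\theta<1$,

$$\|(\tau_z-1)f\|_{-\theta}\lesssim|z|^\theta\|f\|_0,\qquad \|(\tau_z-1)f\|_1\lesssim|z|^\theta\|f\|_{1+\theta}. \tag{2.1}$$

For $\beta\in\{-\theta,0\}$, $0<r\le1$ and $j\ge1$, a frequency cutoff at $1/r$ gives

$$f=f_0+\sum_{|\nu|=j}\partial_x^\nu f_\nu,\qquad \|f_0\|_i\lesssim r^{\beta-i}\|f\|_\beta\quad(i\ge0),\qquad \|f_\nu\|_0\lesssim r^{\beta+j}\|f\|_\beta. \tag{2.2}$$

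Moreover $\|f-f_0\|_{-\theta}\lesssim r^\theta\|f\|_0$.

**(T2) Rough path estimates** [FV, Lemma 10.7 and Theorem 10.26]. Let $q>p-1$. Let $dy=F(y)\,d\zeta$ on an interval of length at most one, where $\zeta$ is smooth and $|\zeta|_p\le R$. If $\|F\|_q\le M$, then $|y_t-y_s|\le C|t-s|^{1/p}$. If $\|F\|_{q+1}\le M$, then $y$ is Lipschitz, in supremum norm, as a function of $\zeta$ (in $\rho_p$) and $F$ (in $\|\cdot\|_q$). The constants depend only on $p,q,R,M$ and the dimensions.

**(T3) Martingale problems** [SV, Theorems 7.2.1 and 11.1.4]. An Itô equation with bounded continuous coefficients and uniformly elliptic diffusion matrix has a unique law. This law is continuous under uniform convergence of the coefficients. In particular, this applies to the pair $(X,Y)$ in (1.6).

**(T4) Smooth coefficients** [DOR, §§2–4]. Let $2<p_1<p<3$. The joint lift of $\boldsymbol\eta$ and a Brownian motion is continuous in probability in $\mathscr C_p$ as a function of $\boldsymbol\eta\in\mathscr C_{p_1}$. For $C_b^\infty$ coefficients, the solution of (1.1) is continuous in $\boldsymbol\eta$ and has locally uniform Gaussian tails. When $\boldsymbol\eta$ is sampled as the lift of an independent Brownian motion, it agrees with the Stratonovich solution.

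## 3. Estimates at one scale

In Sections 3–5, all data are smooth and lie in $\mathcal D(\kappa,R)$. After decreasing $\kappa$ and increasing $R$, we may assume $\frac12<\kappa<1$ and $\gamma:=\kappa+p-2\notin\mathbb N$. Choose a noninteger $q>p-1$ so close to $p-1$ that

$$\kappa':=\gamma-(1-2/p)(1+q)>\tfrac12 .$$

This is possible because $\kappa'\uparrow\kappa$ as $q\downarrow p-1$. Fix

$$\theta\in(1-\kappa',\tfrac12),\qquad 0<\varepsilon\le\min\{\kappa'+\theta-1,\ (\kappa'-\theta)/3\},\qquad N=\lceil p\rceil .$$

Implicit constants may depend on these parameters, on $R,T,d,m$, and on orders of differentiation. They do not depend on the scale or on the particular data. Test functions $f$ belong to $C_b^\infty$.

Let $0<\ell\le1$ and $L=\ell^{2/p}$. Thus $L$ is the order of the displacement of $\eta$ in time $\ell^2$. For a tuple $g=(a,b,k,c,h)\in C_b^\infty$ put $V=(c,h)$ and

$$[g]_\ell=\|a\|_0+\ell\|(b,k)\|_0+\frac L\ell\,\|V(L\,\cdot)\|_q .$$

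We say that $g$ *has size $w$* if $[(\ell\nabla)^jg]_\ell\lesssim w$ for every $j\ge0$. We call $A$ *admissible* if $a\ge(2R)^{-1}I$, $\ell\nabla A$ has size $1$, and

$$\|a\|_0+\ell\|(b,k)\|_0+\|V(L\,\cdot)\|_q\lesssim1 .$$

For fixed smooth $\eta$, the propagator $P[A]$ depends smoothly on $A\in C_b^\infty$, by Duhamel's formula. Write $P^{(r)}[A](g_1,\dots,g_r)$ for its multilinear derivatives.

**Lemma 5.** *Let $A$ be admissible and $0<t-s\le2\ell^2$.*

*(i) For $i,j\ge0$, $\ \|\nabla^jP_{s,t}\nabla^if\|_0\lesssim(t-s)^{-(i+j)/2}\|f\|_0$.*

*(ii) If $g_1,\dots,g_r$ have size $1$, and $r,j\ge0$ with $r+j\ge1$, then*

$$\|(\ell\nabla)^jP^{(r)}_{s,t}[A](g_1,\dots,g_r)f\|_0\lesssim\ell\|f\|_0+\sum_{i=1}^{r+j}\ell^i\|\nabla^if\|_0 .$$

*Proof.* Put $A^\lambda=A+\sum\lambda_ig_i$. Let $\lambda$ range over a small fixed ball, so that $a^\lambda$ stays uniformly elliptic. In this proof, $\partial$ denotes any of the derivatives $\ell\partial_{x_j}$ and $\partial_{\lambda_i}$.

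**Step 1: the flow.** Let $d\varphi=c^\lambda(\varphi)\,d\eta$ and $d\psi=h^\lambda(\varphi)\,d\eta$, with $\varphi_s=x$ and $\psi_s=0$. We claim that on $[s,t]$

$$|\partial^\nu\varphi|+|\partial^\nu\psi|\lesssim\ell\quad(\nu\ne0),\qquad |(\nabla\varphi)^{-1}|+|\psi|\lesssim1. \tag{3.1}$$

Set $y=\varphi/L$ and $J_\nu=\partial^\nu(\varphi,\psi)/\ell$ for $\nu\neq0$. The path $\zeta_u=\eta_{s+\ell^2u}/L$ satisfies $|\zeta|_p\le R$. In this time scale, $d(y,\psi/L)=V^\lambda(Ly)\,d\zeta$. By the chain rule, $dJ_\nu$ is a sum of terms

$$\frac L\ell\,(\partial^\mu V^\lambda)(Ly)\cdot\big(\text{monomial in the }J_{\nu'},\ |\nu'|\le|\nu|\big)\,d\zeta,\qquad\mu\ne0 .$$

By hypothesis, $V^\lambda(L\,\cdot)$ and all the functions $(L/\ell)(\partial^\mu V^\lambda)(L\,\cdot)$ are bounded in $C^q$.

Keep the $J_\nu$ up to any fixed order, and cut off the monomials outside a large ball. This gives a system whose vector fields are bounded in $C^q$. By (T2), there is a constant $\delta>0$ such that its solution moves by at most $\frac12$ for $u\le\delta$. During that time the cutoff is inactive and $|\nabla\varphi-I|\le\frac12$. This proves (3.1) on intervals of length $\delta\ell^2$. Composing boundedly many such flows proves (3.1) on $[s,t]$.

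**Step 2: conjugation.** Let $U_uf=e^{\psi_u}f\circ\varphi_u$. Then $\frac d{du}U_u=U_u(c^\lambda\cdot\nabla+h^\lambda)\dot\eta_u$. Differentiating $U_uP_{u,t}f$ in $u$ gives

$$P_{s,t}=\widetilde P_{s,t}U_t, \tag{3.2}$$

where $\widetilde P$ is the propagator of $\widetilde{\mathcal L}_u=U_u\mathcal L^\lambda U_u^{-1}$.

For the rest of the proof, rescale space by $\ell$ and time by $\ell^2$. Then $\mathcal L^\lambda$ has coefficients $(a^\lambda,\ell b^\lambda,\ell^2k^\lambda)$. By (3.1), $\widetilde{\mathcal L}$ is uniformly elliptic, and its coefficients are bounded together with all their $(x,\lambda)$-derivatives. Its zeroth-order coefficient $\tilde k=\widetilde{\mathcal L}1$ is $O(\ell)$, as are all derivatives of $\tilde k$. Indeed, each term of $\tilde k$ contains $\ell^2k^\lambda$ or a derivative of $\psi$.

**Step 3: proof of (ii).** By the Feynman–Kac formula,

$$P_{s,t}f=\mathbb E\Big[(U_tf)(Z_t)\exp\int_s^t\tilde k(u,Z_u)\,du\Big].$$

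Here $Z$ solves an Itô equation whose coefficients have bounded $(x,\lambda)$-derivatives. So all $(x,\lambda)$-derivatives of $Z$ of positive order have bounded moments.

Differentiate $r+j$ times. Every term contains a derivative of $\tilde k$ or a derivative of $U_tf$. Those of $\tilde k$ are $O(\ell)$. By (3.1), those of $U_tf$ are bounded by the right side of (ii). This proves (ii).

**Step 4: proof of (i).** By (3.1), $U_t\nabla^if$ is a sum of derivatives of order at most $i$ of functions bounded by $C\|f\|_0$. It therefore suffices to prove (i) for $\widetilde P$. We recall the argument, since no time regularity of the coefficients is available.

Write $[\widetilde{\mathcal L},\partial_x^\nu]=\sum_{|\mu|\le|\nu|}\partial_x^\mu\mathcal B_{\mu\nu}$, with first-order operators $\mathcal B_{\mu\nu}$. Then each component of $\widetilde P_{u,t}\nabla^if$ equals $\sum_{|\mu|\le i}\partial_x^\mu w_\mu$, where

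$$-\partial_uw_\mu=\widetilde{\mathcal L}w_\mu+\sum_\nu\mathcal B_{\mu\nu}w_\nu,\qquad |w(t)|\le\|f\|_0 .$$

This system has a scalar principal part. For a small constant $\delta'>0$, ellipticity and Young's inequality show that the Bernstein function $F=\sum_{n\le j}(\delta'(t-u))^n|\nabla^nw|^2$ satisfies

$$(-\partial_u-\tfrac12\tilde a:\nabla^2)F\le CF .$$

The maximum principle gives $|\nabla^jw|\lesssim(t-u)^{-j/2}\|f\|_0$ for every $j$. This proves (i), which is invariant under the rescaling. ∎

## 4. Comparing consecutive scales

Let $\chi$ be smooth and radial, equal to $1$ on $|\xi|\le\frac12$, and supported in $|\xi|\le1$. Put

$$\ell=2^{-n},\qquad A_n=\chi(-i\ell\nabla)A,\qquad \Delta_n=A_{n+1}-A_n,\qquad P^n=P[A_n].$$

We take $n$ large enough that $a_n\ge(2R)^{-1}I$ from that index on. This index is uniform over the data.

**Lemma 6.** *At scale $\ell$, all translates of $A_n+u\Delta_n$, $0\le u\le1$, are admissible. Moreover:*

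- *$\ell\nabla A_n$ has size $\ell^{1/p}$;*
- *$(\ell\nabla)^2A_n$ and $\Delta_n$ have size $\ell^{\kappa'}$;*
- *$\Delta_n=\sum_{j=1}^d(\tau_{\ell e_j}-1)^Ng_j$, where each $g_j$ has size $\ell^{\kappa'}$.*

*Proof.* Bernstein's inequalities give $\|(\ell\nabla)^ja_n\|_0\lesssim\ell^\kappa$ for $j\ge1$, and $\ell\|(\ell\nabla)^j(b_n,k_n)\|_0\lesssim\ell^\kappa$ for $j\ge0$. Since $q>\gamma$, they also give

$$\|(\ell\nabla)^jV_n\|_0\lesssim\ell^j+\ell^\gamma,\qquad\|(\ell\nabla)^jV_n\|_q\lesssim\ell^{\gamma-q}.$$

We have $\|G(L\,\cdot)\|_q\lesssim\|G\|_0+L^q\|G\|_q$ and $(L/\ell)^{1+q}\ell^\gamma=\ell^{\kappa'}$. Hence

$$\frac L\ell\,\big\|((\ell\nabla)^jV_n)(L\,\cdot)\big\|_q\lesssim L\ell^{j-1}+\ell^{\kappa'},\qquad j\ge0 .$$

For the single frequency block $\Delta_n$, the terms $\ell^j$ and $L\ell^{j-1}$ are absent, and the bound for $a$ also holds at $j=0$. This proves all claims except the last.

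The spectrum of $\Delta_n$ lies in $\frac12\le\ell|\xi|\le2$. Split it by a smooth even partition of unity into $d$ pieces, with $(4\sqrt d)^{-1}<\ell|\xi_j|<3$ on the $j$-th piece. There $e^{i\ell\xi_j}-1$ stays away from zero. Define $g_j$ by applying the multiplier $(e^{i\ell\xi_j}-1)^{-N}$ to that piece. It obeys the same bounds as $\Delta_n$. ∎

Put $\mathcal N(f)=\|f\|_0+\sum_{j=1}^{N+1}\ell^{j-1}\|\nabla^jf\|_0$, and fix an integer $K\ge N(1+\theta)/\theta$. Then

$$\mathcal N(f)\lesssim\|f\|_{1+\theta}+\ell^K\|f\|_K. \tag{4.1}$$

Indeed, for $2\le j\le N+1$ we have $\|f\|_j\lesssim\|f\|_{1+\theta}^{1-w}\|f\|_K^w$ with $w=\frac{j-1-\theta}{K-1-\theta}$, and $Kw\le j-1$.

**Lemma 7.** *Let $D=P^{n+1}_{s,t}-P^n_{s,t}$ with $0<t-s\le2\ell^2$. Then:*

*(a) $\|Df\|_0\lesssim\ell^{1+\kappa'}\|f\|_1$.*

*(b) $\|Df\|_{-\theta}\lesssim\ell^{2+\varepsilon}\big(\|f\|_{1+\theta}+\ell^K\|f\|_K\big)$.*

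*(c) If $t-s\ge\ell^2$, then $\|Df\|_\beta\lesssim\ell^\varepsilon\|f\|_\beta$ for $\beta\in\{-\theta,0,1+\theta\}$.*

*Proof.* (a) Apply Lemma 5(ii) to $D=\int_0^1P'[A_n+u\Delta_n](\Delta_n)\,du$.

(b) By Taylor's formula and Lemma 5(ii),

$$\|Df-P'[A_n](\Delta_n)f\|_0\lesssim\ell^{1+2\kappa'}\mathcal N(f).$$

By Lemma 6 it remains to estimate $P'[A_n]((\tau-1)^Ng)$. Here $\tau=\tau_{\ell e}$ for a coordinate vector $e$, and $g$ has size $\ell^{\kappa'}$.

The equation is translation covariant: $P[\tau A]=\tau P[A]\tau^{-1}$. With $\Gamma_j=P'[\tau^{-j}A_n](g)$, this gives

$$P'[A_n](\tau^jg)=\tau^j\Gamma_j\tau^{-j}=\Gamma_j+(\tau^j-1)\Gamma_j\tau^{-j}+\Gamma_j(\tau^{-j}-1).$$

Lemma 5(ii) gives $\|\Gamma_jf\|_0\lesssim\ell^{1+\kappa'}\|f\|_1$. By (2.1), the last two terms applied to $f$ have $C^{-\theta}$ norm at most $C\ell^{1+\kappa'+\theta}\|f\|_{1+\theta}$.

After expanding $(\tau-1)^N$, what remains is $\sum_j(-1)^{N-j}\binom Nj\Gamma_jf$. This is the $N$-th finite difference of

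$$F(y)=P'[\tau_{-y\ell e}A_n](g)f,$$

so it is bounded by $\sup_y\|F^{(N)}(y)\|_0$. Write $A_n^y=\tau_{-y\ell e}A_n$. By the chain rule, $F^{(N)}(y)$ is a finite sum of terms

$$\pm P^{(r+1)}[A_n^y]\big((\ell\partial_e)^{n_1}A_n^y,\dots,(\ell\partial_e)^{n_r}A_n^y,\,g\big)f,\qquad n_i\ge1,\quad\textstyle\sum_i n_i=N .$$

If some $n_i\ge2$, that argument has size $\ell^{\kappa'}$. Otherwise there are $N\ge p$ arguments of size $\ell^{1/p}$. In both cases Lemma 5(ii) bounds the term by $C\ell^{1+2\kappa'}\mathcal N(f)$.

Since $1+2\kappa'\ge1+\kappa'+\theta\ge2+\varepsilon$, (b) follows from (4.1).

(c) For $\beta\in\{-\theta,0\}$, use (2.2) with $r=\ell^{1+\varepsilon}$. By (a) and Lemma 5(i),

$$\|Df\|_0\lesssim\big(\ell^{1+\kappa'}r^{\beta-1}+\ell^{-j}r^{\beta+j}\big)\|f\|_\beta .$$

The first term in the bracket is at most $\ell^{\kappa'-\theta-\varepsilon(1+\theta)}\le\ell^\varepsilon$. The second is at most $\ell^\varepsilon$ for large $j$. Finally, $\|Df\|_\beta\lesssim\|Df\|_0$.

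For $\beta=1+\theta$, interpolate (a) with $\|Df\|_j\lesssim\ell^{-j}\|f\|_0$. The resulting exponent of $\ell$ is $(1+\kappa')(1-\beta/j)-\beta$. It tends to $\kappa'-\theta>\varepsilon$ as $j\to\infty$. ∎

## 5. Proof of Theorem 1

### 5.1 Uniform bounds

Let $T_0=4^{-n_0}$, where $n_0$ will be chosen large. For $n\ge n_0$, let $M_n$ be the least constant such that

$$\|P^n_{s,t}f\|_{\beta_1}\le M_n(t-s)^{-(\beta_1-\beta_0)/2}\|f\|_{\beta_0} \tag{5.1}$$

for all $0<t-s\le T_0$, $\beta_0\in\{-\theta,0\}$ and $\beta_1\in\{0,1+\theta\}$.

If $t-s\le2\ell^2$, then (5.1) holds for both $P^n$ and $P^{n+1}$ with a uniform constant $C_0$. This follows from Lemma 5(i), from (2.2) with $r=\sqrt{t-s}$, and from interpolation. In particular $M_{n_0}\le C_0$. By composition, every $M_n$ is finite.

If $t-s>2\ell^2$, divide $[s,t]$ into $I\ge2$ equal blocks $[t_i,t_{i+1}]$ of length between $\ell^2$ and $2\ell^2$. Let $D_i$ be the operator of Lemma 7 on the $i$-th block. Then

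$$P^{n+1}_{s,t}-P^n_{s,t}=\sum_{i=0}^{I-1}P^{n+1}_{s,t_i}\,D_i\,P^n_{t_{i+1},t}. \tag{5.2}$$

We estimate this operator from $\|\cdot\|_{\beta_0}$ to $\|\cdot\|_{\beta_1}$. By Lemma 7(c), the first and last terms contribute at most

$$C\ell^\varepsilon(M_n+M_{n+1})(t-s)^{-(\beta_1-\beta_0)/2}.$$

For the other terms, note that when $t-u\ge\ell^2$, Lemma 5(i) gives

$$\ell^K\|P^n_{u,t}f\|_K\lesssim\|P^n_{u+\ell^2/2,\,t}f\|_0\lesssim M_n(t-u)^{\beta_0/2}\|f\|_{\beta_0}. \tag{5.3}$$

By Lemma 7(b), these terms therefore contribute at most

$$C\ell^\varepsilon M_nM_{n+1}\sum_{i=1}^{I-2}\ell^2(t_i-s)^{-(\beta_1+\theta)/2}(t-t_{i+1})^{-(1+\theta-\beta_0)/2}.$$

Both singularities have order at most $\frac12+\theta<1$. So the sum is at most $C(t-s)^{\frac12-\theta-(\beta_1-\beta_0)/2}$. Altogether,

$$\|(P^{n+1}_{s,t}-P^n_{s,t})f\|_{\beta_1}\le C\ell^\varepsilon(1+M_n)(1+M_{n+1})(t-s)^{-(\beta_1-\beta_0)/2}\|f\|_{\beta_0}, \tag{5.4}$$

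and consequently

$$M_{n+1}\le\max\big\{C_0,\ M_n+C2^{-n\varepsilon}(1+M_n)(1+M_{n+1})\big\}.$$

The constants $C$ and $C_0$ do not depend on $n_0$. Put $\epsilon_n=C(C_0+2)2^{-n\varepsilon}$. Choose $n_0$ so that $\epsilon_{n_0}<1$ and

$$(1+C_0)\prod_{n\ge n_0}(1-\epsilon_n)^{-1}\le C_0+2 .$$

Induction gives $1+M_n\le(1+C_0)\prod_{n_0\le j<n}(1-\epsilon_j)^{-1}$. Thus $M_n\le C_0+1$ for all $n\ge n_0$.

For smooth data, $A_n\to A$ in $C_b^\infty$, so $P^nf\to Pf$. Hence $P$ satisfies (5.1) with a uniform constant. Summing (5.4) and Lemma 7(a) over scales gives

$$\|(P_{s,t}-P^n_{s,t})f\|_0\lesssim2^{-n\varepsilon}\|f\|_1. \tag{5.5}$$

Both (5.1) and (5.5) extend to $t-s\le T$. To see this, compose boundedly many intervals of length between $T_0/2$ and $T_0$.

The Cauchy–Schwarz inequality gives $P_{s,t}1\cdot P^-_{s,t}1\ge1$, where $P^-$ has $(k,h)$ replaced by $(-k,-h)$. So (1.3) holds for smooth data and smooth $f$. The kernels for smooth data have densities, so mollification extends (1.3) to bounded measurable $f$.

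For fixed $n$, (3.2) and (T2) give $\|P^n_{s,t}f-f\|_0\le C_n(t-s)^{1/p}\|f\|_2$ on short intervals. With (5.5), this yields a modulus of continuity $\omega$, uniform over the data, such that

$$\|P_{s,t}f-f\|_0\le\omega(t-s)\|f\|_2. \tag{5.6}$$

### 5.2 Stability

Take two smooth data. For every $j$ we have $\|(\ell\nabla)^j(A_n-\bar A_n)\|_0\lesssim\ell^{-1}\operatorname{dist}$.

Repeat Step 1 of Lemma 5, with $L$ replaced by $\ell$ and with the driver $\eta_{s+\ell^pu}/\ell$. This rescaling does not increase $\rho_p$. The cut-off vector fields are now bounded in every $C^j$. By the second part of (T2), on intervals of length at most $\delta\ell^p$ the two rescaled flows differ in $C^2$ by $O(\ell^{-1}\operatorname{dist})$. The coefficients of the two operators $\widetilde{\mathcal L}$ then differ uniformly by the same order.

On such an interval, (3.2) and Duhamel's formula give

$$\|(P^n_{s,t}-\bar P^n_{s,t})f\|_0\lesssim\ell^{-1}\operatorname{dist}\sum_{j\le2}\ell^j\|\nabla^jf\|_0 .$$

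We also have $\sum_{j\le2}\ell^j\|\nabla^jP^n_{u,t}f\|_0\lesssim\|f\|_2$ for all $u\le t$. For $t-u\le\ell^2$ this follows from Lemma 5(ii), and otherwise from Lemma 5(i) and (5.1).

Telescope over $O(\ell^{-p})$ intervals and use (5.5). For all $s<t$ we obtain

$$\|(P_{s,t}-\bar P_{s,t})f\|_0\lesssim\big(\ell^\varepsilon+\ell^{-p-1}\operatorname{dist}\big)\|f\|_2 .$$

Optimising in $n\ge n_0$ proves (1.4).

Next split $f$ at frequency $1/r$, as in (T1). Apply (1.4) to the low frequencies, and (5.1) with $(\beta_0,\beta_1)=(-\theta,0)$ to the high frequencies. This gives

$$\|(P_{s,t}-\bar P_{s,t})f\|_0\lesssim\big(r^{-2}\operatorname{dist}^\alpha+r^\theta(t-s)^{-\theta/2}\big)\|f\|_0 .$$

Optimising in $r$ and decreasing $\alpha$ proves (1.5).

Finally, approximate general data by smooth data. By (1.5) the kernels converge in total variation, uniformly in $x$, to a limit independent of the approximation. All the stated properties pass to this limit. ∎

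## 6. The rough SDE and the filter

### Proof of Theorem 2(a)

The finite-dimensional distributions converge by (1.5). Apply (5.6) to translates of a bump function. For every $r>0$ this gives

$$\sup_{j,\ x,\ 0\le t-s\le\delta}\mathbb P\big(|X^j_t-x|>r\ \big|\ X^j_s=x\big)\longrightarrow0\qquad(\delta\to0).$$

By the strong Markov property, Aldous' tightness criterion [Al] holds. The paths are continuous, so the laws are tight on $C([0,T];\mathbb R^d)$. ∎

### Proof of Theorem 2(b)

Call the given exponent $\kappa_1>1$, and apply Sections 3–5 with some $\kappa\in(\frac12,1)$. Take $q$ close to $p-1$ and $\varepsilon$ small. The computation in Lemma 6, with $\kappa_1$ in place of $\kappa$, then shows that $\Delta_n$ has size $\ell^{1+2\varepsilon}$. By Lemma 5(ii), on intervals of length at most $2\ell^2$,

$$\|Df\|_0+\ell^2\|Df\|_2\lesssim\ell^{2+2\varepsilon}\mathcal N(f). \tag{6.1}$$

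**Step 1: smoothing into $C^2$.** Let $M_n'$ be the least constant such that $\|P^n_{s,t}f\|_2\le M_n'(t-s)^{-1}\|f\|_0$ for $0<t-s\le T_0$. For each fixed $n$ it is bounded uniformly over the data. For $t-u\ge\ell^2$, (4.1), (5.1) and (5.3) give

$$\mathcal N(P^n_{u,t}f)\lesssim(t-u)^{-(1+\theta)/2}\|f\|_0 .$$

In (5.2), use the $C^2$ bound of (6.1) on the first block and its $C^0$ bound on the middle blocks. On the last block use Lemma 7(c) with $\beta=0$. Short intervals are covered by Lemma 5(i). We obtain

$$M'_{n+1}\le\max\big\{C,\ M_n'+C\ell^{2\varepsilon}+C(\ell^{2\varepsilon}|\log\ell|+\ell^\varepsilon)M'_{n+1}\big\}.$$

Hence $\sup_nM_n'\lesssim1$.

**Step 2: a $C^2$ bound for smooth $f$.** Fix $f\in C_b^\infty$, and let $M_n''=\sup_{t-s\le T_0}\|P^n_{s,t}f\|_2$. Constants may now depend on $f$. Lemma 5 bounds $M''_{n_0}$. By (4.1) and (5.3), $\mathcal N(P^n_{t_{i+1},t}f)\lesssim1+M_n''$ for every block. Use (5.2), with a single block if $t-s\le2\ell^2$, together with (6.1) and Step 1:

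$$M''_{n+1}\le M_n''+C\ell^{2\varepsilon}(1+|\log\ell|)(1+M_n'').$$

So $\|P_{s,t}f\|_2\lesssim1$ for $t-s\le T_0$, uniformly over the data.

**Step 3: Zvonkin's argument** [Zv]. Take $f(x)=(\cos x_i,\sin x_i)_{i\le d}$. Then $|f(x)-f(y)|\ge\frac12|x-y|$ for $|x-y|\le1$. Let $u^j(r)=P_{r,t}f$, computed with the $j$-th data.

By Step 2, (1.4) and interpolation, $(u^j)$ is bounded in $C^2$ and Cauchy in $C^1$, uniformly for $t-r\le T_0$. By (5.6) and interpolation, there is a uniform $T_1\in(0,T_0]$ such that $\|\nabla u^j(r)-\nabla f\|_0\le\frac14$ for $t-r\le T_1$. For such $r$,

$$|u^j(r,x)-u^j(r,y)|\ge\tfrac14|x-y|\qquad\text{if }|x-y|\le1 .$$

By Itô's formula, $du^j(r,X^j_r)=(\nabla u^j\,\sigma^j)(r,X^j_r)\,dB_r$. The integrands $\nabla u^j\,\sigma^j$ are uniformly Lipschitz and uniformly Cauchy.

Let $S$ be the first time that $|X^i-X^j|=1$, and put $e(r)=\mathbb E\sup_{v\le r\wedge S}|X^i_v-X^j_v|^2$. On an interval $[s,t]$ of length at most $T_1$, Doob's inequality gives

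$$e(r)\le Ce(s)+C\int_s^re(v)\,dv+o(1)\qquad(i,j\to\infty).$$

Gronwall's lemma, applied on finitely many intervals, gives $e(T)\to0$. Thus $(X^j)$ is Cauchy, uniformly in probability. Interlacing two approximating sequences shows that the limit does not depend on the sequence. ∎

### Proof of Theorem 3

Choose $\frac12<\kappa<\min\{1,\gamma+2-p\}$, and set

$$A=\Big(\sigma\sigma^\top,\ \ b-ch-\tfrac12\sum_i(c_i\cdot\nabla)c_i,\ \ -\tfrac12|h|^2-\tfrac12\sum_ic_i\cdot\nabla h_i,\ \ c,\ \ h\Big).$$

Multiplication $C^\kappa\times C^{\kappa-1}\to C^{\kappa-1}$ is continuous because $2\kappa>1$ [BCD, Ch. 2]. So $A$ is well defined and Theorem 1 applies. Write $P^{\boldsymbol\eta}$ for its propagator, and define

$$\Pi_t(\boldsymbol\eta)=\frac{\mu P^{\boldsymbol\eta}_{0,t}}{\mu P^{\boldsymbol\eta}_{0,t}1}.$$

The asserted continuity follows from (1.3) and (1.5). To identify $\Pi_t$ with the filter, it suffices to prove

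$$\mathbb E[f(X_t)G(Y)]=\mathbb E_0\big[(\mu P^{\mathbf Y}_{0,t}f)\,G(Y)\big]. \tag{6.2}$$

Here $f\in C_b^\infty$, $G$ is a bounded continuous function of $Y|_{[0,t]}$, and $Y$ is a Brownian motion under $\mathbb E_0$.

For smooth coefficients, (6.2) is the rough Kallianpur–Striebel formula of [CDFO, DOR]. It follows from Girsanov's theorem, conversion of the $dY$ integrals to Stratonovich form, and (T4). In that case $\mu P^{\mathbf Y}_{0,t}1$ is a conditional expectation of the Girsanov density, so

$$\mathbb E_0\big[(\mu P^{\mathbf Y}_{0,t}1)^2\big]\le e^{t\|h\|_0^2}. \tag{6.3}$$

In general, mollify $b,\sigma,c,h$. The left side of (6.2) converges by (T3). The corresponding tuples $A$ are bounded in the norms defining $\mathcal D(\kappa,R)$ and converge in $\|\cdot\|_{-1}$. By Theorem 1, the integrand on the right converges almost surely. It is uniformly integrable by (6.3). This proves (6.2). ∎

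## 7. Proof of Theorem 4

Both examples use fast loops, as in [Su, Da], together with a Baire category argument. Write $X=(X^{[1]},X^{[2]})$, and similarly for other vectors.

The vector fields will be built from two functions $f,g$ of $x^{[1]}$. Let $\mathcal O$ be the open subset $\{\|f\|_0<r_0\}$ of the closure of $C_b^\infty(\mathbb R)^2$ in $C^\gamma$. It is a Baire space. In each example we consider

$$\Psi(f,g;\eta)=\mathbb E\tanh X_1^{[2]}$$

for an Itô equation whose drift is $c(X)\dot\eta$, with $\eta$ smooth. Put

$$E_n=\big\{(f,g)\in\mathcal O:\ |\Psi(f,g;\eta)|\le\tfrac12\ \text{ for all smooth }\eta\text{ with }|\eta|\le1/n\big\}.$$

Here $|\eta|=|\eta|_p$ in (a), and $|\eta|=|\eta|_2$ in (b). By (T3), $E_n$ is closed in $\mathcal O$. We will show that it contains no ball about a smooth pair $(f_0,g_0)$. Baire's theorem then gives a pair outside $\bigcup_nE_n$.

### Part (a)

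Take $m=2$, $c_1=e_1$, $c_2=fe_1+ge_2$ and $dX=dB+c(X)\dot\eta\,dt$. Since $\mathbb E\tanh B_1^{[2]}=0$, any pair outside $\bigcup_nE_n$ proves (a).

**The loop.** Let $w_0$ be the straight path with increment $e_2$, and $v$ the straight path with increment $\pi e_1$. Define $w_{j+1}=v\,w_j\,v^{-1}w_j^{-1}$, using concatenation and reversal. As $w_j$ is a $j$-fold commutator, its iterated integrals of orders $1,\dots,j$ vanish. Each step multiplies $\int e^{iw^{[1]}}dw^{[2]}$ by $e^{i\pi}-1=-2$.

Let $\zeta$ be a smooth $1$-periodic parametrisation of $w_{N+1}$ with $\zeta_0=0$, where $N=\lceil p\rceil$. Choose $r_0>0$ so that

$$\Big|\int_0^1e^{i(\zeta^{[1]}+r\zeta^{[2]})}\,d\zeta^{[2]}\Big|\ge1\qquad\text{for }|r|\le r_0. \tag{7.1}$$

Fix $p'$ with $\max\{2,\gamma+\frac32\}<p'<p$, and a large constant $M$. For small $\ell$ put

$$\delta=\ell^{p'},\qquad\eta_t=\ell\,\zeta_{t/\delta},\qquad f+ig=f_0+ig_0+M\ell^{p'-3/2}e^{ix/\ell}.$$

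As $\ell\to0$, $(f,g)\to(f_0,g_0)$ in $C^\gamma$. By Chen's relation, full periods do not contribute to iterated integrals of order $j\le p$. Hence $|\eta^{(j)}_{s,t}|\lesssim\ell^j\min\{1,(t-s)/\delta\}^j$, and $|\eta|_p\lesssim\ell^{1-p'/p}\to0$. It suffices to show that $\liminf_{\ell\to0}\Psi(f,g;\eta)>\frac12$.

**Removing the smooth part.** Let $\Phi_t$ be the flow of $dx=c^0(x)\,d\eta$, where $c^0$ is built from $(f_0,g_0)$. By Taylor expansion in iterated integrals, the flow over one period is $\mathrm{id}+O(\ell^{N+2})$ in $C^2$. There are at most $\ell^{-p'}$ periods. So, uniformly for $t\le1$,

$$\Phi_t=\mathrm{id}+\ell\,c^0\zeta_{t/\delta}+O(\ell^2)\quad\text{in }C^2 .$$

Put $Z_t=\Phi_t^{-1}(X_t)$, $z=Z^{[1]}$ and $y=z/\ell$. Identify $\mathbb R^2$ with $\mathbb C$. Itô's formula gives

$$dZ=(I+O(\ell))\,dB+\ell^{-1/2}e^{iy}Q(t/\delta,z)\,dt+O(\ell^{1/2})\,dt, \tag{7.2}$$

where

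$$Q(u,z)=Me^{i(\zeta_u^{[1]}+f_0(z)\zeta_u^{[2]})}\dot\zeta^{[2]}_u .$$

By (7.1), the mean $\bar Q(z)=\int_0^1Q(u,z)\,du$ satisfies $|\bar Q|\ge M$.

**Two averaging identities.** Below, integrals are over $t\in[0,1]$ and errors are measured in $L^2(\mathbb P)$.

Let $G(u,y,z)\in C_b^\infty$ be $1$-periodic in $u$ with mean zero. Let $G_1$ be its mean-zero primitive in $u$. Itô's formula for $\delta\,G_1(t/\delta,y,z)$ gives

$$\int G\,dt=-\frac{\delta}{2\ell^2}\int\partial_y^2G_1\,dt+O(\delta\ell^{-3/2}).$$

The new integrand again has mean zero in $u$. Since $p'>2$, finitely many iterations give

$$\int G(t/\delta,y,z)\,dt=o(\ell^{1/2}). \tag{7.3}$$

Next let $H\in C_b^\infty(\mathbb R)$ and $j\in\{1,2\}$. Itô's formula for $\ell^2e^{ijy}H(z)$ gives

$$\int e^{ijy}H\,dt=\frac{2i}j\,\ell^{1/2}\int e^{ijy}H\operatorname{Re}(e^{iy}Q)\,dt+O(\ell). \tag{7.4}$$

**The limiting drift.** Apply (7.3), then (7.4) with $j=1$, then (7.3) again, and finally (7.4) with $j=2$:

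$$
\begin{aligned}
\ell^{-1/2}\int e^{iy}Q\,dt&=\ell^{-1/2}\int e^{iy}\bar Q\,dt+o(1)\\
&=2i\int e^{iy}\bar Q\operatorname{Re}(e^{iy}Q)\,dt+o(1)\\
&=i\int\big(|\bar Q|^2+e^{2iy}\bar Q^2\big)\,dt+o(1)\\
&=i\int|\bar Q|^2\,dt+o(1).
\end{aligned}
$$

By (7.2), $X_1^{[2]}\ge B_1^{[2]}+M^2+o(1)$. Hence $\liminf\Psi\ge\mathbb E\tanh(B_1^{[2]}+M^2)$, which exceeds $\frac12$ for large $M$. ∎

### Part (b)

Take $\gamma=r_0=\frac12$, $m=3$, and

$$c_1=fe_1,\qquad c_2=ge_2,\qquad c_3=\sqrt{1-f^2}\,e_1,\qquad dX=dB+c(X)(dW+\dot\eta\,dt).$$

For $\eta=0$ this is (1.6) with $Y=W$. Reflection in the second coordinate shows that $\Psi(f,g;0)=0$.

**Robust models lie in $\bigcup_nE_n$.** Suppose that, for $\eta=0$,

$$\mathbb E[\tanh X_1^{[2]}\mid W]=\Theta(\mathbf W)$$

with $\Theta$ continuous on $\mathscr C_p$. By truncation we may assume $|\Theta|\le1$. By continuity of Lyons' extension map we may assume $p<3$. Girsanov's theorem gives

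$$\Psi(f,g;\eta)=\mathbb E\Big[\Theta(\mathbf W)\,e^{\int\dot\eta\,dW-\frac12\int|\dot\eta|^2dt}\Big]=\mathbb E\,\Theta\big(\text{lift of }W+\eta\big).$$

By (T4), the lift of $W+\eta$ tends to $\mathbf W$ in probability as $|\eta|_2\to0$. So $\Psi(f,g;\eta)\to0$, and $(f,g)\in\bigcup_nE_n$.

**Each $E_n$ has empty interior.** Fix $n$, and let

$$\eta^\omega_t=\sqrt{2\lambda/\omega}\,(\cos\omega t,\ \sin\omega t,\ 0).$$

Then $|\eta^\omega|_2\lesssim\sqrt\lambda+\lambda$. Fix $\lambda>0$ so small that $|\eta^\omega|_2\le1/n$ for all $\omega$. As $\omega\to\infty$, these paths converge in $\mathscr C_p$, $2<p<3$, to the pure area path with area $\lambda t$.

For smooth $(f,g)$, (T4) shows that the solutions converge. In the limit, the term $c(X)\dot\eta$ is replaced by the drift $\lambda[c_1,c_2]=\lambda fg'e_2$ (see [Su] or [FV, Ch. 12]). Thus every smooth pair in $E_n$ satisfies

$$\mathbb E\tanh\Big(B_1^{[2]}+\int_0^1g(\xi)\,dW^{[2]}+\lambda\int_0^1(fg')(\xi)\,dt\Big)\le\frac12, \tag{7.5}$$

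where $\xi$ is the first coordinate of the limit. By the choice of $c_3$, $\xi/\sqrt2$ is a standard Brownian motion.

Given a smooth pair $(f_0,g_0)\in\mathcal O$, define

$$f_J+ig_J=f_0+ig_0+J^{-1/4}\sum_{j=1}^J2^{-j/2}e^{i2^jx}.$$

The lacunary sums are bounded in $C^{1/2}$, so $(f_J,g_J)\to(f_0,g_0)$ in $C^{1/2}$. We claim that

$$f_Jg_J'=\tfrac12\sqrt J+H_J'+O(1),\qquad\sup_J\|H_J\|_0<\infty. \tag{7.6}$$

The term $f_Jg_0'$ is bounded. With $v_J=g_J-g_0$, the term $f_0v_J'$ equals $(f_0v_J)'-f_0'v_J$, and $v_J$ is bounded. What remains is

$$J^{-1/2}\sum_{j,r\le J}2^{(r-j)/2}\cos(2^jx)\cos(2^rx).$$

Its constant term is $\frac12\sqrt J$. Its other terms have frequency at least $2^{\max(j,r)-1}$. They have a uniformly bounded primitive, because $\sum_{j,r}2^{(r-j)/2-\max(j,r)}<\infty$. This proves (7.6).

Itô's formula for a primitive of $H_J$ shows that $\int_0^1H_J'(\xi)\,dt$ is bounded in $L^2$. For $(f_J,g_J)$, the argument of $\tanh$ in (7.5) is therefore $\frac\lambda2\sqrt J$ plus a term bounded in $L^2$. So (7.5) fails for large $J$, and $E_n$ contains no ball about $(f_0,g_0)$.

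By Baire's theorem, some pair in $\mathcal O$ lies outside $\bigcup_nE_n$. For that pair the filter has no continuous version. ∎

## References

[Al] D. Aldous, Stopping times and tightness, *Ann. Probab.* 6 (1978).

[BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[BCLL] F. Bugini, M. Coghi, K. Lê, C. Ling, Young parabolic PDEs and the martingale problem for Young SDEs, arXiv:2610.26291.

[BFLZ] F. Bugini, P. K. Friz, K. Lê, H. Zhang, Rough stochastic filtering, arXiv:2509.11825.

[CDFO] D. Crisan, J. Diehl, P. K. Friz, H. Oberhauser, Robust filtering: correlated noise and multidimensional observation, *Ann. Appl. Probab.* 23 (2013), 2139–2160.

[Cl] J. M. C. Clark, The design of robust approximations to the stochastic differential equations of nonlinear filtering, in *Communication Systems and Random Process Theory*, 1978, 721–734.

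[Da] A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, *Appl. Math. Res. Express* (2008).

[DFS] J. Diehl, P. K. Friz, W. Stannat, Stochastic partial differential equations: a rough paths view on weak solutions via Feynman–Kac, *Ann. Fac. Sci. Toulouse Math.* 26 (2017).

[DOR] J. Diehl, H. Oberhauser, S. Riedel, A Lévy area between Brownian motion and rough paths with applications to robust nonlinear filtering and rough partial differential equations, *Stochastic Process. Appl.* 125 (2015).

[FHL] P. K. Friz, A. Hocquet, K. Lê, Rough stochastic differential equations, arXiv:2106.10340.

[FIR] F. Flandoli, E. Issoglio, F. Russo, Multidimensional stochastic differential equations with distributional drift, *Trans. Amer. Math. Soc.* 369 (2017).

[FV] P. K. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge University Press, 2010.

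[GH] L. Galeati, F. A. Harang, Regularization of multiplicative SDEs through additive noise, arXiv:2008.02335.

[Hu] F. Huber, Systems of rough stochastic differential equations I: weak existence and Yamada–Watanabe, arXiv:2609.25231.

[Ly] T. Lyons, Differential equations driven by rough signals, *Rev. Mat. Iberoamericana* 14 (1998).

[MM] T. Matsuda, A. Mayorcas, Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion, arXiv:2312.06473.

[Su] H. J. Sussmann, Limits of the Wong–Zakai type with a modified drift term, in *Stochastic Analysis*, Academic Press, 1991.

[SV] D. W. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.

[Zv] A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift, *Math. USSR-Sb.* 22 (1974), 129–149.
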